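# Monotone paths have the Erdős–Hajnal property

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pach and Tomon proved that an ordered graph has a clique or stable set of polynomial size if neither it nor its complement contains an induced monotone path on $k$ vertices. We show that the hypothesis on the complement is unnecessary. This also strengthens the recent theorem that every unordered path has the Erdős–Hajnal property. We prove a more general statement, which gives the Erdős–Hajnal conjecture for all chains as well. The proof is self-contained.

## 1. Introduction

An *ordered graph* is a finite graph with a linear order on its vertices. A *copy* of an ordered graph $H$ is an induced subgraph isomorphic to $H$ by an order-preserving map. A graph is *$H$-free* if it contains no copy of $H$. The *monotone path* on $k$ vertices has vertices $v_1<\dots<v_k$ and edges $v_iv_{i+1}$.

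Write $\hom(G)$ for the largest size of a clique or stable set in $G$. A graph $H$, ordered or not, has the *Erdős–Hajnal property* if there is $\tau>0$ such that $\hom(G)\ge |G|^\tau$ for every $H$-free $G$. Erdős and Hajnal [5] conjectured that every graph has this property. The ordered version of the conjecture is equivalent [1].

### Previous results

Pach and Tomon [12], extending a theorem of Bousquet, Lagoutte and Thomassé [2], proved a polynomial bound for ordered graphs that exclude both a monotone path and its complement. Later work went further in two directions.

* **Ordered graphs.** Nguyen, Scott and Seymour [10] proved a polynomial bound when $H_1$ and $\overline{H_2}$ are both excluded. Here $H_1,H_2$ are any ordered graphs built by substitution and by adding first or last vertices of degree at most one. For monotone paths on at least four vertices, this still requires a second excluded graph.
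* **Unordered graphs.** After the case $P_5$ was settled in [11], Nguyen [9] and Huang, Zhou and Zhou [8] independently proved that every unordered path has the Erdős–Hajnal property. A further proof, by a Google team, is reported in [9]. Nguyen also obtained the property for the subdivided claw $S_{1,2,s}$, and for the graph $S'_{1,2,s}$ formed from it by joining the neighbours of the centre on the legs of lengths one and two. These include the graphs treated in [7].

### New results

**Theorem 1.** *For every $k$ there is $\tau>0$ such that every ordered graph on $n$ vertices with no induced monotone path on $k$ vertices has a clique or stable set of size at least $n^\tau$.*

To our knowledge this was known only for $k\le3$, where it follows from Dilworth's theorem. Theorem 1 contains the Pach–Tomon theorem. It also implies the theorem for unordered paths, since a $P_k$-free graph may be ordered arbitrarily.

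Write $G(u,v)=1$ if $uv$ is an edge of $G$, and $G(u,v)=0$ otherwise. For $t\ge2$ and a binary word $c_1\dots c_{t-1}$, the corresponding *forward chain* is the ordered graph $H$ on $v_1<\dots<v_t$ with
$$H(v_i,v_{i+1})=c_i,\qquad H(v_i,v_j)=1-c_i\quad(j\ge i+2).$$
Thus $v_{i+1}$ is either the only later neighbour or the only later non-neighbour of $v_i$. A *backward chain* is a forward chain with its order reversed. A *chain* is the underlying unordered graph of a forward chain. Chains arise among the unavoidable induced subgraphs of large prime graphs [3].

**Theorem 2.** *For every forward chain $H$ and every backward chain $J$ there is $\tau>0$ such that every $\{H,J\}$-free ordered graph $G$ satisfies $\hom(G)\ge|G|^\tau$.*

A monotone path is both a forward and a backward chain, so Theorem 1 follows. Taking $J$ to be the reverse of $H$ gives a second consequence.

**Corollary 3.** *Every chain has the Erdős–Hajnal property.*

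The words $1^{s-1}$, $1^s010$ and $1^s011$ give $P_s$, $S_{1,2,s}$ and $S'_{1,2,s}$. So Corollary 3 extends the results of [8, 9] quoted above from these three families of words to all binary words.

### Method and credit

We follow the two-stage plan of [11, 9]. We first find many large sets with almost homogeneous pairs between them, and then use the iterative sparsification of [10].

For one unordered path-free graph, the first stage is due to Nguyen [9], who used a form of the Gyárfás path argument [6]. Our version runs such an argument in both directions of the order and in two graphs at once. It rests on Lemma 4, which takes the place of the embedding and comb lemmas of [13, 12, 4].

In the second stage we choose one typical and one exceptional vertex from each set. This idea comes from the "two-labeled lifts" of [8]. We combine it with a new induction on pairs of graphs, and with the counting argument of [1].

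### Notation

We write $A<B$ if every element of $A$ precedes every element of $B$. A *blockade* is a sequence $B_1<\dots<B_k$ of nonempty sets, called *blocks*. Its *length* is $k$ and its *width* is $\min|B_i|$.

For $\varepsilon<1/2$, the blockade is *$\varepsilon$-pure* for a graph $\Gamma$ if there is a graph $\Gamma^*$ on $[k]$, its *pattern*, such that for all $i\ne j$ and all $u\in B_i$,
$$|\{x\in B_j:\Gamma(u,x)\ne\Gamma^*(i,j)\}|\le\varepsilon|B_j|.$$
A vertex outside a set is *mixed* on that set if it has both a neighbour and a non-neighbour there.

## 2. Separating large sets

Let $N$ be a random subset of a finite set. Its *values* are the sets that it equals with positive probability. For a nonempty set $P$, let
$$\delta_N(P)=\Pr(\text{exactly one of }x,x'\text{ lies in }N),$$
where $x,x'$ are uniform in $P$, and $x,x',N$ are independent.

We say that $N$ *separates* disjoint sets $Y_1,\dots,Y_K$ if, for every ordered pair $i\ne j$, some value of $N$ contains $Y_i$ and is disjoint from $Y_j$. This property is preserved when the $Y_i$ are replaced by subsets.

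**Lemma 4.** *Let $K\ge64$ be an integer and let $Y\neq\emptyset$. Suppose that $\delta_N(P)\ge1/K$ for every $P\subseteq Y$ with $|P|\ge K^{-6}|Y|$. Then $N$ separates some $K$ disjoint subsets of $Y$, each of size at least $K^{-6}|Y|$.*

*Proof.* Put $n=|Y|$, $w=n/K^6$ and $s=K^2$. We choose values $S_1,\dots,S_s$ of $N$ in turn. At time $i$, the *trace* of $x\in Y$ is $\{j\le i:x\in S_j\}$. A *cell* is a class of elements with the same trace, and it is *heavy* if it has at least $w$ elements. Let $\Phi_i$ be the sum of the squared sizes of the heavy cells at time $i$.

For every heavy cell $P$,
$$\mathbb E\big(|P\cap N|^2+|P\setminus N|^2\big)=(1-\delta_N(P))|P|^2\le(1-1/K)|P|^2.$$
Every heavy cell at time $i+1$ lies in a heavy cell at time $i$. We can therefore choose $S_{i+1}$ so that $\Phi_{i+1}\le(1-1/K)\Phi_i$. Then $\Phi_s\le e^{-K}n^2<w^2$, so there are no heavy cells at time $s$.

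Suppose that there are at most $Ks$ heavy cells at every time $i<s$. Each step splits each heavy cell into at most two parts, so at most $2Ksw$ elements leave the union of the heavy cells in that step. All $n$ elements eventually leave. Hence $n\le2Ks^2w=2n/K$, a contradiction.

So at some time $i<s$ there are more than $Ks$ heavy cells. Their traces have at most $s$ different sizes, so $K$ of them have traces of the same size. None of these $K$ traces contains another. Therefore $N$ separates the corresponding cells. ∎

**Lemma 5.** *There is an absolute positive integer $f$ with the following property. Let $K\ge64$ be an integer and let $Y$ be a nonempty ordered set. Let $N_1,\dots,N_4$ be random sets such that $\delta_{N_\sigma}(P)\ge1/K$ for all $\sigma$ and all $P\subseteq Y$ with $|P|\ge K^{-f}|Y|$. Then $Y$ contains a blockade of length $K$ and width at least $K^{-f}|Y|$ that is separated by each $N_\sigma$.*

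*Proof.* We first ignore the order and ask only for disjoint sets. We prove this version for $p$ random sets by induction on $p$, with exponent $f_p$, where $f_1=6$ and $f_p=8f_{p-1}+8$. The case $p=1$ is Lemma 4.

For $p>1$, apply the induction hypothesis to $N_1,\dots,N_{p-1}$ with $L=K^8$ in place of $K$. This gives disjoint sets $W_1,\dots,W_L$ separated by each of them. Shrink these to a common size $w\ge L^{-f_{p-1}}|Y|$. By Lemma 4 applied to their union, $N_p$ separates disjoint sets $Z_1,\dots,Z_K\subseteq\bigcup W_i$, each of size at least $K^2w$.

For each $j$ there are at least $K$ indices $i$ with $|Z_j\cap W_i|\ge w/L$, since otherwise $|Z_j|\le(K-1)w+w<K^2w$. Choose distinct such indices $i(1),\dots,i(K)$ greedily. The sets $Z_j\cap W_{i(j)}$ are separated by all of $N_1,\dots,N_p$, and they have size at least $w/L\ge K^{-f_p}|Y|$. This completes the induction.

Now take $p=4$, and put $f=f_4+1$, $w'=K^{-f_4}|Y|$ and $q=\lceil w'/K\rceil$. Scan $Y$ from left to right in rounds. A round ends as soon as it has scanned $q$ elements of one of our $K$ sets that is not yet used. These $q$ elements form the next block, and that set is declared used.

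In each round, every other unused set loses at most $q-1$ elements. Since $w'-(K-1)(q-1)>q-1$, all $K$ rounds can be completed. ∎

## 3. Pure blockades

In Sections 3 and 4, fix a forward chain $H$ and a backward chain $J$.

**Proposition 6.** *There is a positive integer $d=d(H,J)$ with the following property. Let $K\ge64$ be an integer. Let $G$ and $M$ be $\{H,J\}$-free graphs on the same ordered set $V$, with $|V|\ge K^d$. Then some blockade of length $K$ and width at least $|V|/K^d$ is $1/K$-pure for both $G$ and $M$.*

*Proof.* Let $J^{\rm rev}$ be $J$ with its order reversed. For $\sigma=1,2,3,4$, let $(\Gamma_\sigma,<_\sigma,F_\sigma)$ be, respectively,
$$(G,<,H),\quad(M,<,H),\quad(G,>,J^{\rm rev}),\quad(M,>,J^{\rm rev}).$$
Each $F_\sigma$ is a forward chain, and $\Gamma_\sigma$ ordered by $<_\sigma$ is $F_\sigma$-free. Put $t_\sigma=|F_\sigma|$.

**Avoiding sets.** Fix $\sigma$, and let $v_1,\dots,v_t$ be the vertices of $F_\sigma$ in order. For $1\le r\le t-1$, call a set $S\subseteq V$ *$(\sigma,r)$-avoiding on $Y$* if $\Gamma_\sigma[Y]$ has no copy $u_{r+1}<_\sigma\dots<_\sigma u_t$ of $F_\sigma[v_{r+1},\dots,v_t]$ such that
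$$u_j\in S\iff F_\sigma(v_r,v_j)=1\qquad(r<j\le t).$$
Every set is declared to be $(\sigma,0)$-avoiding. A random set is avoiding if all its values are. We need three facts.

* **(a)** A set that is $(\sigma,r)$-avoiding on $Y$ is $(\sigma,r)$-avoiding on every subset of $Y$.
* **(b)** A set that is $(\sigma,t_\sigma-1)$-avoiding on $Y$ either contains $Y$ or is disjoint from $Y$.
* **(c)** Let $r\le t_\sigma-2$. Suppose that a random set $N$ is $(\sigma,r)$-avoiding on $Y$ and separates $A,B\subseteq Y$, where $A<_\sigma B$. Then the $\Gamma_\sigma$-neighbourhood of every $u\in A$ is $(\sigma,r+1)$-avoiding on $B$.

Facts (a) and (b) are immediate. If (c) fails for $u$, there is a copy of $F_\sigma[v_{r+1},\dots,v_t]$ with first vertex $u$ and all other vertices in $B$. For $r=0$ this is a copy of $F_\sigma$, which is impossible.

For $r\ge1$, the set of later neighbours of $v_r$ is either $\{v_{r+1}\}$ or $\{v_{r+2},\dots,v_t\}$. In the first case, take a value of $N$ containing $A$ and disjoint from $B$. In the second, take one containing $B$ and disjoint from $A$. This value is not $(\sigma,r)$-avoiding on $Y$, a contradiction. This proves (c).

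**The induction.** For disjoint nonempty sets $A,B$, put
$$\Delta_\sigma(A,B)=\Pr\big(\Gamma_\sigma(u,x)\ne\Gamma_\sigma(u,x')\big),$$
where $u\in A$ and $x,x'\in B$ are uniform and independent. If $A'\subseteq A$ and $B'\subseteq B$ each retain a proportion at least $\lambda$, then
$$\Delta_\sigma(A',B')\le\lambda^{-3}\Delta_\sigma(A,B).\tag{1}$$
Call a blockade *good* if it has length $K$, and $\Delta_\sigma(A,B)\le K^{-3}$ for all $\sigma$ and all blocks $A<_\sigma B$.

Let $\mathbf r=(r_1,\dots,r_4)$ with $0\le r_\sigma\le t_\sigma-1$. Call a nonempty set $Y\subseteq V$ *$(\mathbf r,b,a)$-split* if for each $\sigma$ there is a random set $N_\sigma$ that is $(\sigma,r_\sigma)$-avoiding on $Y$ and satisfies
$$\delta_{N_\sigma}(P)\ge K^{-b}\quad\text{for all }P\subseteq Y\text{ with }|P|\ge K^{-a}|Y|.$$

**Claim.** *For every $\mathbf r$ and every positive integer $b$ there is a positive integer $a=a(\mathbf r,b)$, independent of $K,G,M$, such that every $(\mathbf r,b,a)$-split set $Y$ contains a good blockade of width at least $K^{-a}|Y|$.*

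We use downward induction on $\sum r_\sigma$, for all $b$ at once. If some $r_\sigma=t_\sigma-1$, then (b) forces $\delta_{N_\sigma}(Y)=0$. So no set is split, and $a=1$ works.

Otherwise, let $\mathbf r^\sigma$ be $\mathbf r$ with $r_\sigma$ increased by one. For $\sigma=4,3,2,1$, in that order, define
$$b_\sigma=b+4+3\sum_{\sigma'>\sigma}a_{\sigma'},\qquad a_\sigma=a(\mathbf r^\sigma,b_\sigma).$$
Set $a=fb+a_1+a_2+a_3+a_4$.

Let $Y$ be $(\mathbf r,b,a)$-split, with witnesses $N_1,\dots,N_4$. Apply Lemma 5 with $K^b$ in place of $K$, and keep $K$ of the blocks. We obtain a blockade of width at least $K^{-fb}|Y|$ that is separated by every $N_\sigma$.

We shrink its blocks in four passes, $\sigma=1,2,3,4$. In pass $\sigma$ we visit the blocks in the order $<_\sigma$, leaving the first one unchanged. On reaching a later block $B$, choose one of the current blocks $A<_\sigma B$ uniformly, and then choose $u\in A$ uniformly. Let $N$ be the $\Gamma_\sigma$-neighbourhood of $u$. By (c), the random set $N$ is $(\sigma,r_\sigma+1)$-avoiding on $B$. If there is $P\subseteq B$ with
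$$|P|\ge K^{-a_\sigma}|B|\quad\text{and}\quad\delta_N(P)<K^{-b_\sigma},$$
replace $B$ by $P$ and continue.

Suppose that at some point there is no such $P$. The block $B$ has been shrunk at most once in each earlier pass, so
$$K^{-a_\sigma}|B|\ge K^{-fb-a_1-\dots-a_\sigma}|Y|\ge K^{-a}|Y|.$$
Together with (a) and $b_\sigma\ge b$, this shows that $B$ is $(\mathbf r^\sigma,b_\sigma,a_\sigma)$-split. The witnesses are $N$ and the $N_{\sigma'}$ with $\sigma'\ne\sigma$. By induction, $B$ contains a good blockade of width at least $K^{-a_\sigma}|B|\ge K^{-a}|Y|$, as required.

We may therefore assume that all four passes are completed. The final width is at least $K^{-a}|Y|$. When $B$ is replaced by $P$ in pass $\sigma$, the number $\delta_N(P)$ is the average of $\Delta_\sigma(A,P)$ over the fewer than $K$ blocks $A<_\sigma B$. Those blocks do not change again in this pass. So at the end of pass $\sigma$,
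$$\Delta_\sigma(A,B)\le K^{1-b_\sigma}\quad\text{for all blocks }A<_\sigma B.$$
By (1), the later passes multiply this bound by at most $K^{3\sum_{\sigma'>\sigma}a_{\sigma'}}$. The result is $K^{-b-3}$, so the final blockade is good. This proves the Claim.

**Conclusion.** Let $a=a(\mathbf 0,1)$ and $d=a+1$. Since $|V|\ge K^d$, every $P\subseteq V$ with $|P|\ge K^{-a}|V|$ has at least two elements. A uniformly random subset $N$ of $V$ has $\delta_N(P)\ge1/4$ for every such $P$. Thus $V$ is $(\mathbf 0,1,a)$-split, and it contains a good blockade of width at least $K^{-a}|V|$.

Fix $\Gamma\in\{G,M\}$ and blocks $A<B$. Let $u,u'\in A$ and $x,x'\in B$ be uniform and independent. Using goodness in both directions,
$$\Pr(\Gamma(u,x)\ne\Gamma(u',x'))\le\Pr(\Gamma(u,x)\ne\Gamma(u,x'))+\Pr(\Gamma(u,x')\ne\Gamma(u',x'))\le2K^{-3}.$$
Let $\rho\le1/2$ be the proportion of pairs in $A\times B$ on which $\Gamma$ takes its minority value. Then $\rho\le2\rho(1-\rho)\le2K^{-3}$.

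Simultaneously delete from each block every vertex that, for one of the two graphs and some other block $B$, forms more than $|B|/(2K)$ minority pairs with $B$. By Markov's inequality, each block loses a proportion at most $2K\cdot4K^{-2}\le1/2$. The remaining blockade is $1/K$-pure for both graphs and has width at least $|V|/K^d$. ∎

## 4. A criterion for a polynomial bound

The next lemma is an application of iterative sparsification [10, 11]. Its last step is the standard passage from the quasi-Erdős–Hajnal property to the Erdős–Hajnal property [13].

**Lemma 7.** *Let $\mathcal A$ be a class of pairs $(G,M)$ of $\{H,J\}$-free graphs on a common ordered set, closed under restriction to subsets. Suppose that a positive integer $C$ has the following property.*

> $(*)$ *Let $(G,M)\in\mathcal A$, and let $B_1<\dots<B_\ell$ be $1/(10\ell)$-pure for both $G$ and $M$. If some vertex preceding $B_1$ is mixed in $G$ on every $B_i$, then $\ell\le\hom(G^*)^C$.*

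*Then there is $\tau>0$ such that $\hom(G)\ge|G|^\tau$ for all $(G,M)\in\mathcal A$.*

*Proof.* Let $(G,M)\in\mathcal A$ and $n=|G|$. Call a nonempty set $S$ *$\eta$-restricted* if $G[S]$ has at most $\eta|S|^2$ edges or at most $\eta|S|^2$ non-edges. Fix one of these two kinds that meets the bound, and call pairs of that kind *rare*. Put $D=2+d(6C+2)$, with $d$ from Proposition 6.

**Step 1.** *Suppose that a blockade of length $K$ and width $w$ is $1/K$-pure for $G$, and that $\hom(G^*)\ge q$ for a positive integer $q$. Then its union contains a $1/q$-restricted set of size at least $w$.*

Take $q$ blocks on which the pattern is constant, and choose a uniformly random $w$-subset of each, independently. In the union of these subsets, the expected number of pairs that disagree with the constant is at most
$$\frac{qw^2}2+\frac{q^2w^2}{2K}\le\frac{(qw)^2}{q},$$
since $q\le K$. So some choice works.

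**Step 2.** *Let $k\ge64$ be an integer, and let $S$ be $k^{-3}$-restricted with $s=|S|\ge k^D$. Then $S$ contains one of the following:*

* *a $k^{-6}$-restricted set of size at least $s/k^D$;*
* *$k$ disjoint sets of size at least $s/k^D$ that are pairwise complete or pairwise anticomplete in $G$.*

At most $2s/k$ vertices lie in more than $s/k^2$ rare pairs of $S$. Delete them, and let $U$ be the rest. We perform the following operation $k$ times. Each time it removes at most $4s/k^2$ vertices from $U$, so $|U|\ge s/2$ throughout.

Put $\ell=k^{6C}$ and $K=k^2\ell$. Let $T$ consist of the last $\lceil s/k^2\rceil$ vertices of $U$. Then $|T|\ge K^d$. By Proposition 6, $T$ contains a blockade of length $K$ and width at least $s/k^D$ that is $1/K$-pure for both graphs. If $\hom(G^*)\ge k^6$, Step 1 gives the first outcome.

Otherwise, $(*)$ shows that no vertex of $U\setminus T$ is mixed in $G$ on $\ell$ of the blocks. So there is a block $B$ on which at most $s\ell/K=s/k^2$ vertices of $U\setminus T$ are mixed. Record $B$, and fix $x\in B$. Remove from $U$ the set $T$, the vertices mixed on $B$, and the vertices forming a rare pair with $x$. This removes at most $4s/k^2$ vertices, and no remaining vertex forms a rare pair with any vertex of $B$.

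The $k$ recorded blocks give the second outcome.

**Step 3.** *There is a constant $E$ such that, if $n\ge2$, then for some $k\ge2$ there are $k$ disjoint sets of size at least $n/k^{12E}$ that are pairwise complete or pairwise anticomplete in $G$.*

Put $K_0=4^{64^3}$, and let $E\ge D$ be the least integer with $64^E\ge K_0^d$. If $n<64^{2E}=2^{12E}$, two singletons suffice.

Otherwise, apply Proposition 6 with $K=K_0$. By the Ramsey bound $R(q,q)\le4^q$ and Step 1, there is a $64^{-3}$-restricted set of size at least $n/64^E$. So we may take the largest integer $k\ge64$ such that $k^{2E}\le n$ and there is a $k^{-3}$-restricted set $S$ with $|S|\ge n/k^E$. Note that $|S|\ge k^E\ge k^D$.

Suppose that $k^{4E}>n$. A random $k$-subset of $S$ contains at most $1/k$ rare pairs in expectation. Hence $S$ contains a clique or stable set of size $k$, and its singletons suffice.

Suppose instead that $k^{4E}\le n$. By the maximality of $k$, there is no $k^{-6}$-restricted set of size at least $n/k^{2E}$. Since $|S|/k^D\ge n/k^{2E}$, the second outcome of Step 2 holds and gives the required sets.

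**Step 4.** We show that $\alpha(G)\omega(G)\ge n^{1/(12E)}$, by induction on $n$. This is clear for $n=1$. For $n\ge2$, let $X_1,\dots,X_k$ be the sets from Step 3. Whether they are pairwise complete or pairwise anticomplete,
$$\alpha(G)\omega(G)\ge\sum_{i=1}^k\alpha(G[X_i])\,\omega(G[X_i])\ge k\,(n/k^{12E})^{1/(12E)}=n^{1/(12E)}.$$
Thus $\tau=1/(24E)$ works. ∎

## 5. Proof of Theorem 2

Fix $J$ and use induction on $t=|H|$. If $H$ or $J$ has two vertices, then every $\{H,J\}$-free graph is complete or edgeless. So assume that both have at least three vertices.

Let $H$ have vertices $v_1<\dots<v_t$ and word $c_1\dots c_{t-1}$. Then $H'=H-v_1$ is a forward chain. By induction, there is $\gamma>0$ such that
$$\hom(G)\ge|G|^\gamma\quad\text{for every }\{H',J\}\text{-free }G.\tag{2}$$

Let $G,M$ be graphs on the same ordered set. A pair of vertices is *marked* in $(G,M)$ if $G$ and $M$ differ on it. Call $(G,M)$ *admissible* if both graphs are $\{H,J\}$-free and every copy of $H'$ in $G$ contains a marked pair. Admissibility is preserved by restriction to subsets.

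For $2\le m\le t$, a *marked $m$-chain* in $(G,M)$ is a sequence $u_1<\dots<u_m$ such that $u_{m-1}u_m$ is marked and
$$G(u_p,u_q)=H(v_p,v_q)\quad\text{whenever }p\le m-2\text{ and }p<q\le m.$$

**Proposition 8.** *For each $m\in\{2,\dots,t\}$ there is $\tau_m>0$ such that $\hom(G)\ge|G|^{\tau_m}$ whenever $(G,M)$ is admissible and has no marked $m$-chain.*

This implies Theorem 2, as follows. Given an $\{H,J\}$-free graph $G$, let $M$ take the value $1-c_{t-1}$ on every pair. A chain with at least three vertices has both an edge and a non-edge, so $M$ is $\{H,J\}$-free. The last two vertices of any copy of $H'$ in $G$ form a marked pair, so $(G,M)$ is admissible. A marked $t$-chain would be a copy of $H$ in $G$. Hence $\hom(G)\ge|G|^{\tau_t}$.

*Proof of Proposition 8.* We use induction on $m$. If there is no marked $2$-chain, there is no marked pair. Then $G$ is $H'$-free, and (2) gives $\tau_2=\gamma$.

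Now let $2\le m<t$, and suppose that $\tau_m$ exists. Let $\mathcal A$ be the class of admissible pairs with no marked $(m+1)$-chain. By Lemma 7, it suffices to verify $(*)$ with
$$C=\lceil1+1/\gamma+m+m/\tau_m\rceil.$$
So let $(G,M)\in\mathcal A$, and let $B_1<\dots<B_\ell$ be $1/(10\ell)$-pure for both graphs, with patterns $G^*$ and $M^*$. Let $v$ precede $B_1$ and be mixed in $G$ on every block. Put $Q=G^*$ and $h=\hom(Q)$. We may assume that $\ell\ge2$, so $h\ge2$.

**Two vertices from each block.** Since $v$ is mixed on $B_i$, we can choose $y_i\in B_i$ so that at least half of the vertices $z\in B_i$ satisfy $G(v,z)\ne G(v,y_i)$. After choosing all the $y_i$, choose $z_1,\dots,z_\ell$ in turn, with $z_i\in B_i$, so that
$$G(v,z_i)\ne G(v,y_i)\tag{3}$$
and
$$\Gamma(z_i,z_j)=\Gamma(z_i,y_j)=\Gamma^*(i,j)\qquad(i\ne j,\ \Gamma\in\{G,M\}).\tag{4}$$
This is possible. When $z_i$ is chosen, (4) imposes fewer than $4\ell$ conditions, and each excludes at most $|B_i|/(10\ell)$ vertices. In total, fewer than $|B_i|/2$ vertices are excluded.

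Define a graph $R$ on $[\ell]$ by $R(i,j)=G(y_i,y_j)$.

**The pair $(Q,R)$ is admissible.** The graphs $Q$ and $R$ are isomorphic, as ordered graphs, to $G[z_1,\dots,z_\ell]$ and $G[y_1,\dots,y_\ell]$. So both are $\{H,J\}$-free.

Suppose that $i_2<\dots<i_t$ is a copy of $H'$ in $Q$ on which $Q$ and $R$ agree. By (3), we can choose $x_p\in\{y_{i_p},z_{i_p}\}$ with $G(v,x_p)=H(v_1,v_p)$ for $2\le p\le t$. By (4) and the agreement of $Q$ and $R$, we have $G(x_p,x_q)=Q(i_p,i_q)$ for all $p\ne q$. So $v,x_2,\dots,x_t$ is a copy of $H$ in $G$, a contradiction.

**The pair $(Q,R)$ has few marked $m$-chains.** Fix $i_1<\dots<i_{m-1}$ and $e\in\{0,1\}$. Let $X$ be the set of $j$ such that $(i_1,\dots,i_{m-1},j)$ is a marked $m$-chain in $(Q,R)$ and $Q(i_{m-1},j)=e$. We claim that $G^*$ and $M^*$ agree on $X$.

Suppose that they differ on $j,k\in X$, where $j<k$. Define
$$u_p=z_{i_p}\quad(p\le m-2),\qquad u_{m-1}=y_{i_{m-1}},\qquad
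(u_m,u_{m+1})=\begin{cases}(z_j,y_k)&\text{if }c_{m-1}=e,\\(y_j,z_k)&\text{otherwise.}\end{cases}$$
Then $u_1<\dots<u_{m+1}$. We check that this is a marked $(m+1)$-chain in $(G,M)$.

* Let $p\le m-2$. By (4), the adjacency of $u_p$ to each later $u_q$ is given by $Q$. For $q\le m-1$ it therefore equals $H(v_p,v_q)$. The same holds for $q=m$ and $q=m+1$, because
$$Q(i_p,j)=Q(i_p,k)=H(v_p,v_m)=1-c_p=H(v_p,v_{m+1}).$$
* By (4), $G(u_{m-1},z_j)=G(u_{m-1},z_k)=e$. The pairs $i_{m-1}j$ and $i_{m-1}k$ are marked in $(Q,R)$, so $G(u_{m-1},y_j)=G(u_{m-1},y_k)=1-e$. Hence $G(u_{m-1},u_m)=c_{m-1}$ and $G(u_{m-1},u_{m+1})=1-c_{m-1}$, as required.
* By (4), $G(u_m,u_{m+1})=G^*(j,k)\ne M^*(j,k)=M(u_m,u_{m+1})$. So the last pair is marked.

This contradicts $(G,M)\in\mathcal A$, and proves the claim.

It follows that $\{z_j:j\in X\}$ contains no marked pair of $(G,M)$. By admissibility, $Q[X]$ is $H'$-free, so (2) gives $|X|\le h^{1/\gamma}$. Summing over $e$ and $i_1,\dots,i_{m-1}$, we see that $(Q,R)$ has at most $2h^{1/\gamma}\ell^{m-1}$ marked $m$-chains.

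**Counting.** Let $s=\lfloor h^{1/\tau_m}\rfloor+1$. Since $(Q,R)$ is admissible and $s^{\tau_m}>h$, the induction hypothesis shows that every $s$-subset of $[\ell]$ contains a marked $m$-chain of $(Q,R)$.

If $s\le\ell$, a uniformly random $s$-subset contains any given $m$-set with probability at most $(s/\ell)^m$. Therefore
$$1\le2h^{1/\gamma}\ell^{m-1}(s/\ell)^m,\qquad\text{that is,}\qquad\ell\le2h^{1/\gamma}s^m.$$
The last inequality also holds if $s>\ell$. Finally, $h\ge2$ gives $s\le h^{1+1/\tau_m}$, and so $\ell\le h^C$.

This verifies $(*)$ and proves Proposition 8. Theorem 2, Theorem 1 and Corollary 3 follow. ∎

## 6. Remarks

**The exponent.** Let $T=|H|+|J|$. The induction in Proposition 6 has depth at most $2T$. Each level turns a bound $a(\mathbf r,b)\le\lambda b$ into one with $O(\lambda^4)$ in place of $\lambda$. Hence $d\le2^{2^{O(T)}}$. Lemma 7 gives $1/\tau=O(dC)$, so each of its at most $T^2$ applications multiplies the reciprocal of the exponent by $O(dT)$. Thus Theorem 2 holds with $\tau=2^{-2^{O(T)}}$, and Theorem 1 with $\tau=2^{-2^{O(k)}}$.

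**A question.** The backward chain $J$ is needed only for Proposition 6. We do not know whether every forward chain has the ordered Erdős–Hajnal property on its own.
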